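# Planar vector fields without versal deformations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a class of smooth vector fields on $S^2$, of codimension six, none of which has a versal deformation with finitely many parameters. This holds for the weak topological equivalence and for arbitrary continuous changes of parameters. The obstruction is a homeomorphism of the circle that is determined by the vector field and can be read from the bifurcations in any generic unfolding.

We then use this example to show that versality fails in the local theory as well: there are planar singular points of finite codimension with no finite-parameter versal deformation.

## 1. Introduction

The standard way to describe the bifurcations of a degenerate vector field $v$ is to find a *versal deformation* [A72]. This is one family with finitely many parameters from which every other deformation of $v$ is obtained, up to equivalence, by a change of parameters. The saddle-node, Andronov–Hopf and Bogdanov–Takens families are the basic examples.

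If the conjugating homeomorphisms must depend continuously on the parameters, then functional moduli appear even in simple families [R87]. Arnold [AAIS] introduced the *weak* equivalence, which drops this requirement, and conjectured that generic families on $S^2$ are weakly structurally stable. Ilyashenko, Kudryashov and Schurov [IKS] found numerical invariants in three-parameter unfoldings of the polycycle "tears of the heart", and functional invariants in six-parameter families. Goncharuk, Kudryashov and Solodovnikov [GKS] added the unstable examples "ears" and "glasses". Goncharuk and Kudryashov [GK2] obtained any finite number of invariants with four parameters, and functional invariants with five. Finer invariants of "tears of the heart" are studied in [GK1, IMS1, IMS2].

These results do not rule out versal deformations. The functional invariants of [IKS, GK2] are relations between finitely many numerical moduli, and finitely many moduli can be included among the parameters. The infinite sequence of invariants found in [GK2] depends on the unfolding and disappears when parameters are added. Two questions remain.

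**Vector fields on the sphere:** *does every vector field of finite codimension have a finite-parameter versal deformation?*

A negative answer, based on infinitely many robust invariants, was announced as a plan in [GKS, Section 5]. We know of no published proof. Theorems 1 and 2 give one.

**Singular points:** *does every planar singular point of finite codimension have a finite-parameter versal deformation?*

Theorem 3 shows that the answer is again negative.

The main difficulty is that the change of parameters is only continuous. Near a saddle loop with characteristic number $\lambda$ and splitting $\varepsilon$, a separatrix makes about $\ln(-\ln\varepsilon)/|\ln\lambda|$ turns [IKS, GKS]. A change of parameters may let $\lambda$ drift by $o(1)$, and this can shift the number of turns by an unbounded amount. So we use only the order of growth of this number.

We compare it with the winding near a polycycle through a saddle-node, where the number of turns is governed by the iterated logarithm of $1/\varepsilon$. The order of growth of $\ln(-\ln\varepsilon)$ determines the iterated logarithm up to $o(1)$. This gives each winding separatrix an invariant *phase* in $\mathbb R/\mathbb Z$. A disappearing semi-stable cycle then moves two separatrices around the circle, and their phases trace the graph of a homeomorphism.

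Several ingredients come from earlier work. Comparing the sparkling connections on the two sides of one broken edge is the idea of [IKS]. The passage of separatrices through a disappearing semi-stable cycle was studied in [MP, GIS] and used to produce invariants in [GK2]. Marking separatrices by their limit sets is suggested in [GKS]. We also use the classical distortion estimate of Denjoy and Kopell, and a comparison of iterated exponentials like the one in [W].

## 2. Preliminaries

### 2.1. Families and equivalences

All vector fields and families are $C^\infty$. A *deformation* of $v$ is a local family $V=\{v_\alpha\}$, $\alpha\in(\mathbb R^k,0)$, with $v_0=v$. The number of parameters is always finite.

**Definition 1.** Let $u$ and $w$ be vector fields, both on $S^2$ or both on open discs in the plane. An *equivalence* from $u$ to $w$ is an orientation-preserving topological embedding $H$ of the domain of $u$ into the domain of $w$ that takes the oriented orbits of $u$ onto the oriented orbits of the restriction of $w$ to the image of $H$.

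On the sphere this is the usual orbital topological equivalence.

**Definition 2** (cf. [AAIS]). A local family $V=\{v_\alpha\}$ is *weakly induced* from a local family $W=\{w_\mu\}$ if there is a germ of a continuous map $\chi\colon(\mathbb R^k,0)\to(\mathbb R^m,0)$ such that, for every small $\alpha$, there is an equivalence from $v_\alpha$ to $w_{\chi(\alpha)}$. A deformation $W$ of $v$ is *weakly versal* if every deformation of $v$ is weakly induced from $W$.

For deformations of a germ $v$ at $0\in\mathbb R^2$, we require this for some representatives of $V$ and $W$ on discs $U$ and $U'$ around $0$, whose closures contain no other singular point of $v$.

Nothing is assumed about the dependence of the equivalences on $\alpha$, not even the tracing of separatrices used in [GKS, GK2]. Weakly equivalent families are weakly induced from each other. So the absence of weakly versal deformations implies the absence of versal deformations for all the stronger equivalences.

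### 2.2. Main Theorems

**Theorem 1.** *There is a non-empty submanifold $\mathbf M$ of codimension $6$ in the space of vector fields on $S^2$ such that no $v\in\mathbf M$ has a weakly versal deformation.*

*More precisely, for every $d$ the field $v$ has a deformation with $d+6$ parameters, transverse to $\mathbf M$, that is not weakly induced from any deformation of $v$ with fewer than $d$ parameters.*

**Theorem 2.** *To each $v\in\mathbf M$ one can assign a homeomorphism $F_v$ of $\mathbb R/\mathbb Z$ with the following properties.*

1. *Let $V$ be a deformation of $v\in\mathbf M$ transverse to $\mathbf M$, and let $W$ be any deformation of $\tilde v\in\mathbf M$. If $V$ is weakly induced from $W$, then $F_v=F_{\tilde v}$.*
2. *For every $v\in\mathbf M$ and every $d$, there are points $\vartheta_1,\dots,\vartheta_d$ and a deformation $v_\beta\in\mathbf M$, $\beta\in(\mathbb R^d,0)$, of $v$ such that $\beta\mapsto(F_{v_\beta}(\vartheta_j))_{j=1}^d$ is a local homeomorphism.*

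In the terminology of [GKS], the values $F_v(\vartheta)$ are infinitely many robustly invariant functions on $\mathbf M$.

**Theorem 3.** *For every sufficiently large $n$ there is a non-empty open set $\mathcal O$ of homogeneous polynomial vector fields of degree $n$ on $\mathbb R^2$ such that no smooth germ*
$$v(z)=v_n(z)+O(|z|^{n+1}),\qquad v_n\in\mathcal O,$$
*has a weakly versal deformation.*

These singular points have finite multiplicity $n^2$. They occur in an open set of families with $n(n+1)-2$ parameters.

## 3. Vector fields with a "theta"

### 3.1. Special classes of degenerate vector fields

The characteristic number of a hyperbolic saddle is $|\lambda_-|/\lambda_+$, where $\lambda_-<0<\lambda_+$ are its eigenvalues. A *saddle-node* is a singular point of multiplicity two with one non-zero eigenvalue. A *separatrix* is an orbit that bounds a hyperbolic sector, and a *connection* is an orbit that is a separatrix at both ends. A closed orbit is *of the first kind* if it bounds a disc with exactly one singular point.

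Our examples contain the following graph.

```
      .--<-- b --<-- N --<-- a --<--.
     /               A               \
    L ------>------- l ------>------- R       Z
     \               B               /
      '------<------ c ------<------'
```

**Definition 3.** Let $v$ be a vector field on $S^2$, or on a disc with no singular points on its boundary. We write $v\in\widehat{\mathbf M}$ if $v$ has a compact invariant region, the *core*, that is a sphere with four holes bounded by limit cycles $K_1^\pm,K_2^\pm$, and the following conditions hold.

1. The core contains a saddle-node $N$ with a negative eigenvalue. All other singular points of $v$ are non-degenerate.
2. The core contains saddles $L,R$ and connections $l\colon L\to R$, $a\colon R\to N$, $b\colon N\to L$, $c\colon R\to L$. We also allow $c$ to be a chain of two connections through one more saddle $J$. The graph cuts the core into parts $A,B,Z$, adjacent respectively to
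$$\Pi_A=l\cup a\cup b,\qquad \Pi_B=l\cup c,\qquad \Pi_Z=a\cup b\cup c.$$
The part $A$ is on the left of $l$. Each of $A$ and $B$ occupies exactly one hyperbolic sector at each adjacent vertex. Thus the parabolic sector of $N$ and the remaining, *free*, separatrices of the vertices lie in $Z$.
3. The product of the characteristic numbers of the saddles on $\Pi_B$ is less than $1$.
4. The part $Z$ is a disc. Its singular points are sinks and sources, and each free separatrix tends to one of them.
5. The part $A$ is bounded by $\Pi_A$ and by the cycles $K_1^-,K_2^-$, which repel on both sides. Its interior contains exactly one singular point, a saddle $E$, and exactly one closed orbit $C$. This orbit separates $\Pi_A$ from $E,K_1^-,K_2^-$. The orbits between $C$ and $\Pi_A$ go from $C$ to $\Pi_A$. The stable separatrices of $E$ come from $K_1^-$ and $K_2^-$, and its unstable separatrices $\gamma_1,\gamma_2$ tend to $C$.
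6. The part $B$ is bounded by $\Pi_B$ and by the cycles $K_1^+,K_2^+$, which attract on both sides. Its interior contains exactly one singular point, a saddle $I$, and no closed orbits. The stable separatrices of $I$ come from $\Pi_B$, and the unstable ones tend to $K_1^+$ and $K_2^+$.
7. The cycles $K_1^\pm$ are of the first kind, and the cycles $K_2^\pm$ are not.

The cycle $C$ is semi-stable. We denote by $\gamma_1$ the separatrix that follows counterclockwise the one coming from $K_1^-$. Apart from 1 and 3, all the conditions are topological.

We call $v$ *regular* if the sinks and sources in $Z$ are hyperbolic. Let $\mathbf M$ be the set of regular fields on $S^2$ without $J$ for which the cycles $K_j^\pm$ are hyperbolic and $C$ has multiplicity two.

To construct such a field, join local models of $L,R,N$ by flow boxes along the graph. By Lemma 1 below, $\Pi_A$ attracts and $\Pi_B$ repels, so there are closed transversals near them. Fill the discs behind these transversals as prescribed, with one singular point behind $K_1^\pm$ and three behind $K_2^\pm$. In $Z$ put one source, which emits the free separatrices of $R$ and $N$, and one sink, which absorbs the free separatrix of $L$.

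Near any of its points, $\mathbf M$ is given by six equations: $N$, the four connections, and the semi-stable cycle survive. Indeed, Lemma 1 prevents the birth of closed orbits near $\Pi_A$ and $\Pi_B$ under these equations, and the other conditions are open. The equations are independent, because they can be violated one at a time by perturbations with small supports. So $\mathbf M$ has codimension $6$.

### 3.2. Perturbations

Fix $v\in\widehat{\mathbf M}$. Surround the sinks and sources of $Z$ by small discs, and the cycles $K_j^\pm$ by narrow annuli, all with boundaries transverse to $v$. We call these sets *traps*. For a field $w$ close to $v$, the free separatrices, the stable separatrices of $E$ and the unstable separatrices of $I$ still meet their traps. An orbit that meets a trap is not a connection.

Let $\mathcal S(v)$ be the set of fields $w$ in a small neighbourhood of $v$ for which $N$ and the connections on $\Pi_Z$ survive. For $w\in\mathcal S(v)$, the edge $l$ splits into an unstable separatrix $l^u$ of $L$ and a stable separatrix $l^s$ of $R$.

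Fix a cross-section $\Gamma$ to $l$. Choose a coordinate $x$ on it that vanishes at $l^s$ and is positive on the side of $A$. Let $l^u$ meet $\Gamma$ at $x=-\varepsilon(w)$. With $y=-x$, the return maps on the two halves of $\Gamma$ are
$$x\mapsto\Delta_w(x)-\varepsilon,\qquad y\mapsto D_w(y)+\varepsilon, \tag{1}$$
where $\Delta_w$ and $D_w$ are increasing and vanish at $0$.

Let $\pi_w$ be the Poincaré map near $C$, in a coordinate $z$ that vanishes on $C$ and increases towards $\Pi_A$. Then $\pi_v(z)>z$ for $z\ne0$. Put $\eta(w)=\min(\pi_w(z)-z)$. The field $w$ has no closed orbit near $C$ if and only if $\eta(w)>0$.

Finally, fix closed transversals $Y_A$, between $C$ and $\Pi_A$, and $Y_B$, between $\Pi_B$ and $I$.

## 4. Sparkling separatrix connections

We write $f\asymp g$ if $f/g$ lies between two positive constants. The constants are uniform in $w\in\mathcal S(v)$.

### 4.1. Monodromy maps

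Put $\Phi_w(s)=-\ln\Delta_w(e^{-s})$ and $\Psi_w(s)=-\ln D_w(e^{-s})$.

**Lemma 1.** *There are constants $s_*$, $0<p<1<q$ and $0<\kappa<\kappa'<1$ such that for all $w\in\mathcal S(v)$ and $s\ge s_*$,*
$$e^{ps}\le\Phi_w(s)\le e^{qs}-1,\qquad(\ln\Phi_w)'(s)\ge p,\qquad\kappa s\le\Psi_w(s)\le\kappa's.$$

*Proof.* Near a vertex, choose $C^5$ coordinates, continuous in $w$, that straighten the stable manifold and the unstable (or centre) manifold. After a change of time the field becomes
$$\dot x=xf(x,y),\qquad\dot y=-y,\qquad f\in C^2,$$
and the hyperbolic sector is the positive quadrant. Fix a small $r$. Let $T(s)$ be the time that the orbit of $(e^{-s},r)$ takes to reach $x=r$. In logarithmic charts, the correspondence map is $s\mapsto T(s)-\ln r$. The variational equation gives
$$T'(s)=\frac{\exp\int_0^T xf_x\,dt}{f(r,re^{-T})}. \tag{2}$$

At a saddle with characteristic number $\lambda$ we have $f(0,0)=1/\lambda$ and $\int x\,dt=O(r)$. Hence $T'=\lambda(1+O(r))$.

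At $N$ we have $f=xg(x)+yh(x,y)$ with $g(0)>0$. Since $\int y\,dt\le r$, the function $\xi=x\exp(-\int_0^t yh\,dt)$ satisfies $\xi\asymp x$ and $\dot\xi\asymp\xi^2$. So $T\asymp e^s$ and $\int x^2dt=O(1)$. Moreover, $xf_x=f+O(x^2)+O(y)$ and $\int f\,dt=s+\ln r$. Thus (2) gives $T'\asymp e^s$.

The maps along the edges are diffeomorphisms fixing $0$. In logarithmic charts they have the form $s+O(1)$, with derivative $1+o(1)$.

The map $\Phi_w$ passes $R$, $N$ and $L$ in this order. Therefore $\ln\Phi_w\asymp s$ and $(\ln\Phi_w)'\asymp1$. The map $\Psi_w$ passes only saddles. For small $r$ and large $s$, its derivative is close to the product of their characteristic numbers, which is less than $1$. $\square$

In particular, $\Delta_w(x)<x/2$ and $D_w(y)>2y$ for small positive $x,y$. By (1), there are three possibilities for $l^u$.

- If $\varepsilon<0$, it tends to a closed orbit near $\Pi_A$.
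- If $\varepsilon=0$, it coincides with $l^s$.
- If $\varepsilon>0$, it crosses $Y_B$, and then tends to $I$ or enters the trap around $K_1^+$ or $K_2^+$.

### 4.2. Phases

Define $\operatorname{slog}\colon[0,\infty)\to[0,\infty)$ by
$$\operatorname{slog}t=t\quad(0\le t\le1),\qquad\operatorname{slog}e^t=\operatorname{slog}t+1.$$
It is an increasing $1$-Lipschitz homeomorphism. Its key property is
$$t,t'\to\infty,\quad\ln t\asymp\ln t'\quad\Longrightarrow\quad\operatorname{slog}t-\operatorname{slog}t'\to0. \tag{3}$$
Indeed, the double logarithms of $t$ and $t'$ differ by $O(1)$, so the triple logarithms differ by $o(1)$.

Call a finite or infinite sequence $(s_k)$ *admissible* if $s_0\ge s_*$ and $e^{ps_k}\le s_{k+1}\le e^{qs_k}$. If $s_*$ is large, then such a sequence satisfies
$$s_{k+1}\ge2s_k,\qquad\tfrac p2s_{k+1}\ge e^{ps_k/2},\qquad2qs_{k+1}\le e^{2qs_k}.$$
Therefore the segments
$$\Lambda_k=\bigl[\operatorname{slog}(ps_k/2)-k,\ \operatorname{slog}(2qs_k)-k\bigr]$$
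are nested. Each contains $\operatorname{slog}s_k-k$, and by (3) their lengths tend to zero uniformly.

For $0<x\le e^{-s_*}$, apply this to $s_k=\Phi_w^k(-\ln x)$. The common point of the segments is the *phase* $\theta_w(x)$. A change of $\Gamma$ or of the coordinate changes $s_k$ by $O(1)$, so it does not affect the phase modulo $1$.

**Lemma 2.** *The phase $\theta_w(x)$ is continuous in $(w,x)$ and strictly decreasing in $x$, and $\theta_w(\Delta_w(x))=\theta_w(x)+1$.*

*Proof.* Only strict monotonicity needs an argument. Let $s_0<s_0'$. For large $s_*$ we have $\Phi_w'\ge p\Phi_w\ge2$, so $s_k'-s_k\to\infty$. Then
$$\ln(s'_{k+1}/s_{k+1})\ge p(s_k'-s_k)\to\infty.$$
Eventually $ps_k'/2>2qs_k$, and the two segments $\Lambda_k$ are disjoint. $\square$

If $\varepsilon(w)=0$, the orbits that cross $Y_A$ tend to $\Pi_A$. By Lemma 2, the phase defines a homeomorphism
$$\theta_w\colon Y_A\to\mathbb R/\mathbb Z,$$
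continuous in $w$. If also $\eta(w)>0$, then $\gamma_1$ and $\gamma_2$ cross $Y_A$. We denote their phases by $\theta_1(w)$ and $\theta_2(w)$.

**Lemma 3.** *Let $w_i\to w$ in $\mathcal S(v)$, with $\varepsilon(w_i)>0$ and $\varepsilon(w)=0$. Let $x_i\to x\in(0,e^{-s_*})$, and suppose that the orbit of $w_i$ through $x_i$ is $l^s$. Then*
$$\operatorname{slog}\bigl(-\ln\varepsilon(w_i)\bigr)\to\theta_w(x)\pmod1.$$

*Proof.* Fix $i$ and write $\Delta=\Delta_{w_i}$, $\varepsilon=\varepsilon(w_i)$. Let $x^0=x_i>x^1>\dots>x^n=0$ be the successive returns to $\Gamma$. Then $\Delta(x^{n-1})=\varepsilon$, so $x^k\ge\varepsilon$ for $k<n$. For $k+1<n$, formula (1) gives
$$\Delta(x^k)/2\le x^{k+1}\le\Delta(x^k).$$
By Lemma 1, the sequence $-\ln x^0,\dots,-\ln x^{n-1},-\ln\varepsilon$ is admissible. Thus $\operatorname{slog}(-\ln\varepsilon)-n\in\Lambda_k$ for all $k\le n$.

For fixed $k$ and $i\to\infty$ we have $n>k$, and $\Lambda_k$ tends to the corresponding segment for $(w,x)$. It remains to let $k\to\infty$. $\square$

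### 4.3. Counting the turns

Orient $Y_B$ as the boundary of the side containing $I$. Identify it with $\mathbb R/\mathbb Z$, continuously in $w$, so that the stable separatrices of $I$ meet it at $0$ and $1/2$, and the arc $(0,1/2)$ flows to the trap around $K_1^+$.

**Lemma 4.** *Let $w_t\in\mathcal S(v)$, $0\le t\le1$, be a continuous path with $\varepsilon(w_0)=0$ and $\varepsilon(w_t)>0$ for $t>0$. Let $\omega(t)\in\mathbb R$, $t>0$, be a continuous lift of the point $l^u\cap Y_B$. Then*
$$|\omega(t)|\asymp\ln\bigl(-\ln\varepsilon(w_t)\bigr)\qquad\text{as }t\to0.$$

*Proof.* The orbits of $w_t$ define a local homeomorphism from the half $y>0$ of $\Gamma$ to $Y_B$. Lift it to a real function $h_t(y)$, continuous in $(t,y)$ and strictly monotone in $y$. The difference $h_t(D_{w_t}(y)+\varepsilon)-h_t(y)$ is a non-zero integer, constant by continuity.

Put $y_0=\varepsilon$ and $y_{k+1}=D_{w_t}(y_k)+\varepsilon$, and stop at the first $y_n>e^{-s_*}$. The point $y_n$ lies in a fixed compact interval, so $h_t(y_n)$ is bounded. Up to an additive constant, $\omega(t)=h_t(y_0)$. Hence $|\omega(t)|\asymp n$.

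Since $D_{w_t}(y_k)\le y_{k+1}\le2D_{w_t}(y_k)$, Lemma 1 shows that each step multiplies $-\ln y_k$ by a factor between $\kappa/2$ and $\kappa'$. So $n\asymp\ln(-\ln\varepsilon)$. $\square$

### 4.4. The semi-stable cycle and the modulus

For $\eta(w)>0$, let $y_j(w)\in Y_A$ be the point where $\gamma_j$ crosses $Y_A$. For smooth families, the next lemma is essentially contained in [MP, GIS]. We need it for continuous paths and for a cycle of any multiplicity.

**Lemma 5.** *There is a homeomorphism $G\colon Y_A\to Y_A$ without fixed points that has the following property. For any continuous path $w_t\to v$ with $\eta(w_t)>0$ for $t>0$, the set of limit points of $(y_1(w_t),y_2(w_t))$ as $t\to0$ is the graph of $G$. The map $G$ depends only on the restriction of $v$ to the side of $Y_A$ containing $C$.*

*Proof.* If $\pi_w(z)>z$, put
$$\rho_w(z,z')=\frac{z'-z}{\pi_w(z)-z},\qquad z'\in[z,\pi_w(z)].$$
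Suppose that the segment $[z,\pi_w(z)]$ and its first $n$ images lie in $[-\delta,\delta]$. These segments have disjoint interiors. So the oscillation of $\ln(\pi_w^n)'$ on the first one is at most $2\delta\max|\pi_w''/\pi_w'|$. Thus $\pi_w^n$ changes ratios of lengths of subsegments, and in particular $\rho_w$, by a factor $e^{O(\delta)}$.

Write $\pi=\pi_v$. Let $z_1<z_2<\pi(z_1)<0$ be points of $\gamma_1$ and $\gamma_2$ on the cross-section to $C$. By the distortion estimate, the limits
$$\sigma=\lim_{n\to\infty}\rho_v(\pi^nz_1,\pi^nz_2),\qquad\rho_+(z,z')=\lim_{n\to\infty}\rho_v(\pi^{-n}z,\pi^{-n}z')\quad(z>0)$$
exist, and $0<\sigma<1$. Moreover, $\rho_+$ is continuous, and $\rho_+(z,\cdot)$ is a homeomorphism from $[z,\pi(z)]$ to $[0,1]$.

Define $\hat G(z)$ by $\rho_+(z,\hat G(z))=\sigma$. This map is continuous, commutes with $\pi$, and satisfies $z<\hat G(z)<\pi(z)$. It descends to a continuous map $G$ of $Y_A$ without fixed points.

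Now let $w\to v$ with $\eta(w)>0$, and suppose that $\pi_w^{n(w)}(z_j(w))\to\zeta_j>0$ for $j=1,2$. Fix $\delta$, then a large $k$, and apply the distortion estimate between the iterates $k$ and $n(w)-k$. In the limit, $\rho_v(\pi^kz_1,\pi^kz_2)$ and $\rho_v(\pi^{-k}\zeta_1,\pi^{-k}\zeta_2)$ differ by a factor $e^{O(\delta)}$. Letting $k\to\infty$ and then $\delta\to0$, we get $\zeta_2=\hat G(\zeta_1)$. So all limit points lie on the graph of $G$.

Given a small $\zeta>0$ and $t_0>0$, some iterate of $z_1(w_{t_0})$ exceeds $\zeta$, while the same iterate of $z_1(w_t)$ is negative for small $t$. By continuity, some iterate of $z_1(w_t)$ equals $\zeta$ for some $t\in(0,t_0)$. So the limit set is the whole graph.

Exchanging $\gamma_1$ and $\gamma_2$ shows that the limit set is also a graph over the second factor. Hence $G$ is a homeomorphism. $\square$

**Definition 4.** The *modulus* of $v\in\widehat{\mathbf M}$ is $F_v=\theta_v\circ G\circ\theta_v^{-1}$.

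By Lemmas 2 and 5, the graph of $F_v$ is the set of limit points of $(\theta_1(w_t),\theta_2(w_t))$ along any continuous path $w_t\to v$ in $\mathcal S(v)$ with $\varepsilon=0$ and $\eta>0$.

**Lemma 6.** *For every $d$ there are vector fields $\xi_1,\dots,\xi_d$, supported in a collar of $Y_A$, and points $\vartheta_1,\dots,\vartheta_d$ with the following properties. For small $\beta$ we have $v_\beta=v+\sum\beta_j\xi_j\in\widehat{\mathbf M}$, and $\beta\mapsto(F_{v_\beta}(\vartheta_j))_j$ is a local homeomorphism. The fields $\xi_j$ depend only on $G$ and on the restriction of $v$ to the collar.*

*Proof.* Take a collar $Y_A\times[0,1]$ on the side of $\Pi_A$ in which $v=\partial/\partial t$. Since $G$ has no fixed points, we can choose $y^1,\dots,y^d\in Y_A$ so that the $2d$ points $y^j,G(y^j)$ are distinct.

Put $\xi_j=\psi(t)\varphi_j(y)\,\partial/\partial y$. Here $\psi$ is a bump function with integral $1$, and $\varphi_j$ equals $1$ near $G(y^j)$ and vanishes near the other $2d-1$ points. The correspondence map $g_\beta$ across the collar fixes each $y^j$ and sends $G(y^j)$ to $G(y^j)+\beta_j$. The perturbation does not change $G$, and it replaces $\theta_v$ by $\theta_v\circ g_\beta$. For $\vartheta_j=\theta_v(y^j)$ we obtain
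$$F_{v_\beta}(\vartheta_j)=\theta_v\bigl(G(y^j)+\beta_j\bigr).\qquad\square$$

## 5. Comparing two families

### 5.1. Statement of the theorem and its consequences

Throughout this section, $v,\tilde v\in\widehat{\mathbf M}$, the field $v$ is regular, and either both graphs contain $J$ or neither does.

**Theorem 4.** *Let $u_{\varepsilon,\eta}\in\mathcal S(v)$ be a continuous family, defined for small $\varepsilon,\eta\ge0$, with $u_{0,0}=v$, $\varepsilon(u_{\varepsilon,\eta})=\varepsilon$ and $\eta(u_{\varepsilon,\eta})=\eta$. Let $w_{\varepsilon,\eta}$ be a continuous family with $w_{0,0}=\tilde v$. If for all $(\varepsilon,\eta)$ there is an equivalence from $u_{\varepsilon,\eta}$ to $w_{\varepsilon,\eta}$, then $F_v=F_{\tilde v}$.*

We first deduce the two theorems on the sphere.

*Proof of Theorem 2.* A deformation transverse to $\mathbf M$ contains a subfamily $u_{\varepsilon,\eta}$ as in Theorem 4. Composing with $\chi$ gives the family $w_{\varepsilon,\eta}$, and part 1 follows. Part 2 is Lemma 6. $\square$

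*Proof of Theorem 1.* Take $v_\beta$ from Lemma 6, and add six parameters to obtain a deformation $V$ transverse to $\mathbf M$. Suppose that $V$ is weakly induced by $\chi$ from a deformation $W$ of $v$ with $m$ parameters.

For small $\beta$, the field $w=w_{\chi(0,\beta)}$ is close to $v$ and equivalent to $v_\beta$. So it satisfies the topological conditions of Definition 3. Conditions 1 and 3 hold by Lemma 7 below, since the vertices of its graph are the continuations of $N,L,R$. Hence $w\in\widehat{\mathbf M}$.

The family $V$ is still transverse to $\mathbf M$ at $(0,\beta)$. Applying Theorem 4 at this point, we get
$$F_{v_\beta}=F_{w_{\chi(0,\beta)}}.$$
By Lemma 6, the continuous map $\beta\mapsto\chi(0,\beta)$ is injective near $0\in\mathbb R^d$. Invariance of domain gives $m\ge d$. Since $d$ is arbitrary, $W$ is not weakly versal. $\square$

The rest of this section proves Theorem 4.

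### 5.2. Tracing the separatrices

**Lemma 7.** *Let $u\in\mathcal S(v)$, let $w$ be close to $\tilde v$, and let $H$ be an equivalence from $u$ to $w$. Then $w\in\mathcal S(\tilde v)$, and $H$ maps the vertices of the graph, the edges of $\Pi_Z$, and the separatrices $l^u,l^s$ to the corresponding objects of $w$.*

*Proof.* The point $H(N)$ has index zero. So the saddle-node of $\tilde v$ survives in $w$, and it is $H(N)$.

The saddles $H(L),H(R),H(J)$ are joined to it by chains of connections. Connections avoid the traps, so these saddles are among the saddles $L,R,J,E,I$ of $w$.

Both stable separatrices of $H(L)$ are connections, which excludes $R$, $J$ and $E$. Since $v$ is regular, one unstable separatrix of $H(L)$ tends to a sink. This excludes $I$, whose unstable separatrices stay in annuli without singular points. So $H(L)=L$. Reversing time gives $H(R)=R$. The saddle $H(J)$ has an incoming and an outgoing connection, so it is neither $E$ nor $I$. Hence $H(J)=J$.

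The free separatrices of $w$ meet traps. It follows that, for each edge of $\Pi_Z$, both separatrices of $w$ that continue its ends are connections. Suppose that they do not coincide. There are two cases.

- The unstable one passes on the $Z$-side of the stable one. Then it either enters the parabolic sector of $N$, or follows the free unstable separatrix of the next saddle into a trap.
- The stable one passes on the $Z$-side of the unstable one. Then in reverse time it follows the free stable separatrix of the preceding vertex into a trap.

In either case one of the two separatrices is not a connection, a contradiction. So $w\in\mathcal S(\tilde v)$.

The map $H$ preserves $a$ and $b$, which are the only connections at $N$. It also preserves the cyclic order of separatrices at $L$ and $R$. This identifies $c$, $l^u$ and $l^s$. $\square$

### 5.3. Invariance of the phases

**Lemma 8.** *Let $u_t\in\mathcal S(v)$ and $w_t$, $0\le t\le1$, be continuous paths, with $w_t$ close to $\tilde v$. Suppose that for each $t$ there is an equivalence from $u_t$ to $w_t$. Suppose also that $\eta(u_0)>0$, $\varepsilon(u_0)=0$, and $\varepsilon(u_t)>0$ for $t>0$. Then $\varepsilon(w_0)=0$, $\eta(w_0)>0$, and $\theta_j(w_0)=\theta_j(u_0)$ for $j=1,2$.*

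*Proof.* **Step 1: the signs of $\varepsilon$ and $\eta$.** By Lemma 7, $w_t\in\mathcal S(\tilde v)$. The equality $\varepsilon=0$ means that $l^u$ ends at $R$, so $\varepsilon(w_t)=0$ exactly when $t=0$. Hence $\varepsilon(w_t)$ has constant sign for $t>0$. By Lemma 4, the separatrix $l^u$ of $u_t$ ends at a saddle for some $t>0$. The same is then true for $w_t$, which rules out $\varepsilon(w_t)<0$.

In $u_0$, the polycycle $\Pi_A$ is the $\omega$-limit set of a separatrix of a saddle. So the same holds in $w_0$. This saddle can only be $E$. Indeed, the unstable separatrices of the other saddles in the core are connections or meet traps, and orbits from outside cannot cross the annular traps. A closed orbit near $C$ would separate $E$ from $\Pi_A$. Thus $\eta(w_0)>0$.

**Step 2: comparing the splittings.** For $t>0$, the point $l^u\cap Y_B$ lies in one of the four sets
$$\{0\},\qquad(0,\tfrac12),\qquad\{\tfrac12\},\qquad(\tfrac12,1).$$
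The set is determined by the topology of the phase portrait. For the two arcs, $l^u$ tends to a closed orbit, and this orbit is of the first kind only for $(0,\frac12)$. For the two points, $l^u$ ends at $I$. The points are distinguished by the kind of the closed orbit that attracts the next separatrix of $I$ counterclockwise.

So $u_t$ and $w_t$ give the same set. The difference of the two lifts $\omega(t)$ is therefore never $1/2$ modulo $1$. Being continuous, it is bounded. By Lemma 4,
$$\ln(-\ln\varepsilon(u_t))\asymp\ln(-\ln\varepsilon(w_t)).$$
Now (3) gives
$$\operatorname{slog}(-\ln\varepsilon(u_t))-\operatorname{slog}(-\ln\varepsilon(w_t))\to0\qquad\text{as }t\to0. \tag{4}$$

**Step 3: sparkling connections.** Fix $j$, and follow the successive returns of $\gamma_j$ to $\Gamma$ for the field $u_t$. For $t=0$ they are all positive. For a small $t>0$, one of them is non-positive by (1). By continuity, there is a sequence $t_i\to0$, $t_i>0$, such that $\gamma_j=l^s$ for $u_{t_i}$.

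Then the separatrix $l^s$ of $w_{t_i}$ also comes from a saddle. In reverse time it crosses $Y_A$ and passes the disappeared cycle $C$, so this saddle is $E$. The label $j$ is determined by the kind of the closed orbit from which the preceding stable separatrix of $E$ comes. Hence $\gamma_j=l^s$ for $w_{t_i}$ as well.

By Lemma 3, along the sequence $t_i$ the two terms of (4) tend modulo $1$ to $\theta_j(u_0)$ and $\theta_j(w_0)$. So these phases are equal. $\square$

*Proof of Theorem 4.* For each small $\eta>0$, apply Lemma 8 to the paths $\varepsilon\mapsto u_{\varepsilon,\eta}$ and $\varepsilon\mapsto w_{\varepsilon,\eta}$. It shows that $w_{0,\eta}$ lies in $\mathcal S(\tilde v)$, has zero splitting and no closed orbit near $C$, and satisfies
$$(\theta_1,\theta_2)(u_{0,\eta})=(\theta_1,\theta_2)(w_{0,\eta}).$$
As $\eta\to0$, the limit sets of the two sides are the graphs of $F_v$ and $F_{\tilde v}$. $\square$

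## 6. Singular points without versal deformations

We shall place small copies of our example near a degenerate singular point. This alone is not enough. The family $W$ might imitate them by fields with the same phase portrait that violate conditions 1 or 3 of Definition 3. To force condition 1, we use up the whole multiplicity of the singular point. To force condition 3, we create the saddle $J$ from a saddle-node.

We need three standard facts.

- In a smooth deformation of a singular point of multiplicity $\mu$, the multiplicities of the nearby singular points add up to at most $\mu$. This follows from the Malgrange preparation theorem [GG].
- A singular point of index zero has multiplicity at least two.
- A singular point of multiplicity two is either a saddle-node or a cusp, and these are not topologically equivalent [ALGM].

### 6.1. A second saddle-node

Modify Definition 3 by replacing $J$ with a saddle-node $N'$ that has a positive eigenvalue. The first half of $c$ is its only stable separatrix. The second half is one of its unstable separatrices, and its parabolic sector lies in $Z$. In condition 3 we take the product for $L$ and $R$.

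Let $\mathbf M_0$ be the class of such fields for which the sinks and sources of $Z$ and the cycles $K_j^\pm$ are hyperbolic, and $C$ has multiplicity two. They are constructed as in Section 3.1, with the parabolic sector and the free separatrix of $N'$ flowing to the sink of $Z$.

**Lemma 9.** *The class $\mathbf M_0$ is locally given by eight independent equations: $N$, $N'$, the five connections, and the semi-stable cycle survive. Suppose that a field is close to a given field of $\mathbf M_0$, that $N'$ splits into a saddle $J$ and a source, and that the other seven equations hold. Then this field belongs to $\widehat{\mathbf M}$ and is regular.*

*Proof.* It suffices to check that $\Pi_A$ attracts and $\Pi_B$ repels in collars of a uniform size. The rest follows from transversality on compact sets.

For $\Pi_A$, the proof of Lemma 1 applies without change. Near $N'$ the divergence is positive. By Liouville's formula, the derivative of the correspondence map past $N'$ or $J$ is bounded below by a positive constant. The characteristic numbers of $L$ and $R$ have product less than $1$, so $D(y)>2y$ on a uniform interval.

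Finally, the characteristic number of $J$ is close to $0$, and its free stable separatrix comes from the new source. $\square$

### 6.2. A polynomial model with only real singular points

**Lemma 10.** *For every sufficiently large $n$ there is a polynomial vector field $X$ of degree $n$ with the following properties.*

1. *Its restriction to some disc belongs to $\mathbf M_0$.*
2. *Its homogeneous part $X_n$ of degree $n$ has no zeros in $\mathbb C^2\setminus\{0\}$.*
3. *All its zeros in $\mathbb C^2$ are real, and all except $N$ and $N'$ are simple.*
4. *The eight equations of $\mathbf M_0$ have independent differentials at $X$ on the space of polynomial fields of degree less than $n$.*

By Bézout's theorem, $X$ then has $n^2$ real zeros, counted with multiplicity.

*Proof.* **Step 1: factorization.** Take a field of $\mathbf M_0$ on the sphere, and remove a small disc around a hyperbolic sink behind $K_2^-$. We get a field $X^0$ on a closed disc $\Omega$, and the indices of its singular points add up to $1$.

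By an orientation-preserving diffeomorphism, place the singular points on the $x$-axis so that the indices of the simple ones alternate. Let $g(x)$ be a polynomial with exactly these roots, double at $N$ and $N'$. Choose its sign so that $e=(y,g(x))$ has the same indices as $X^0$.

Near a simple zero, $X^0=Me$ for a smooth matrix function $M$ with $\det M>0$. Near a double zero, we can choose the germ of the diffeomorphism so that the components of $X^0$ and of $e$ generate the same ideal. Then $X^0=Me$ with $M$ invertible. Rotating this germ by $180^\circ$ reverses the sign of $\det M$, so again we may take $\det M>0$.

At a regular point, the matrices with $Me=X^0$ and $\det M>0$ form a non-empty convex set. A partition of unity therefore gives $X^0=Me$ on all of $\Omega$. After a change of time, $\det M=1$.

The map $M\colon\Omega\to SL_2(\mathbb R)$ is homotopic to the identity. So it is a product of maps close to the identity, and hence a product of unipotent triangular matrices. Thus $X^0$ is obtained from $e$ by finitely many *elementary operations*
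$$(P,Q)\mapsto(P,Q+\varphi P),\qquad(P,Q)\mapsto(P+\varphi Q,Q),$$
with smooth $\varphi$.

Append six more elementary operations with $\varphi=\lambda_i\varphi_i$. The $\varphi_i$ are bump functions with small disjoint supports on the five connections and on $C$, chosen so that the perturbations are transverse to the orbits. We obtain a family $X^0_\lambda$, with $\lambda$ in a small cube. With suitable signs, the $i$th of the six functions that measure the splittings and $\eta$ has the sign of $\lambda_i$.

**Step 2: split families.** Call a continuous family of real polynomial pairs $(P_\lambda,Q_\lambda)$ *split* if the following two conditions hold.

- The highest homogeneous parts of $P_\lambda$ and $Q_\lambda$ do not depend on $\lambda$, and their product is a product of pairwise non-proportional real linear forms.
- The common complex zeros are the zeros of $e$, with the same multiplicities, together with some simple real points outside $\Omega$.

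Write $g=\pm\prod(x-x_i)$, and take distinct real numbers $\kappa_i$. The pair $(y,\pm\prod(x-x_i+\kappa_iy))$ is split, and it differs from $e$ by one elementary operation.

We claim that an elementary operation applied to a split family can be approximated by a split family, in any $C^k$-norm on $\Omega$ and uniformly in $\lambda$. First approximate $\varphi$ by a polynomial. Then replace $(P,Q+\varphi P)$ by
$$\Bigl(P,\ Q\prod_{i=1}^s(1-\ell_i/\rho)+\varphi P\Bigr), \tag{5}$$
where $\ell_i$ are generic real linear forms, $\deg Q+s>\deg(\varphi P)$, and $\rho$ is large. The other operation is treated symmetrically.

As $\rho\to\infty$, the pair (5) tends to $(P,Q+\varphi P)$ on $\Omega$. Its highest parts have the required form. Its zeros are those of $(P,Q)$, together with the intersections of the curve $P=0$ with the lines $\ell_i=\rho$.

After rescaling by $\rho$, these intersections tend to the zeros of the highest part of $P$ on the lines $\ell_i=1$. These zeros are real, simple and distinct, and the highest part of $Q$ does not vanish at them. So for large $\rho$ the new zeros are real, simple and far from $\Omega$, for all $\lambda$ in the cube. This proves the claim.

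**Step 3: conclusion.** By induction, a split family $X_\lambda$ approximates $X_\lambda^0$ as closely as we wish. Applying (5) with $\varphi=0$, we can make the degrees of both components equal to any large $n$.

The points $N$ and $N'$ remain double zeros with non-zero trace, so they are saddle-nodes for all $\lambda$. By the Poincaré–Miranda theorem, the other six equations hold for some $\lambda$. Let $X$ be the corresponding field. It has properties 1–3.

Polynomial fields are dense in $C^k(\Omega)$. So the eight differentials at $X^0$ are independent on the polynomial fields of some fixed degree. This remains true at nearby points of $\mathbf M_0$, which gives property 4 for large $n$. $\square$

### 6.3. Proof of Theorem 3

Let $\mathcal O$ be a small neighbourhood of $X_n$, and let $v$ be a germ as in the theorem. By property 2 of Lemma 10, its multiplicity is $n^2$. Fix $d$. We construct a deformation $V$ of $v$ that is not weakly induced from any deformation of $v$ with fewer than $d$ parameters.

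**Step 1: small copies of the model.** As $\nu\to0$, the fields $\nu^{-n}v(\nu z)$ converge to $v_n$ with all derivatives on compact sets. So the field
$$\nu^{-n}v(\nu z)+(X-X_n)(z)$$
is close to $X$ on a disc containing all zeros of $X$. By property 4 and the implicit function theorem, we can bring it into $\mathbf M_0$ by adding a small polynomial field of degree less than $n$. The simple zeros persist.

Undoing the rescaling, we obtain fields
$$v(z)+\nu^np_\nu(z/\nu),$$
where $\deg p_\nu<n$ and the coefficients of $p_\nu$ are bounded. They tend to $v$ in $C^\infty$. Thus there is a sequence $u_i\to v$ of fields in $\mathbf M_0$ whose cores shrink to the origin. Each $u_i$ has $n^2$ singular points, counted with multiplicity, and these also tend to the origin.

**Step 2: the deformation.** For each $i$, choose seven vector fields $\zeta^i_1,\dots,\zeta^i_7$ with small disjoint supports. The first one splits $N'$, the next five split the five connections, and the last one changes $\eta$. Choose also $\xi^i_1,\dots,\xi^i_d$ as in Lemma 6, in a collar disjoint from these supports. Their construction does not involve the part $B$, so it applies to $u_i$.

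Let $\psi_i(\tau)$ be bump functions with disjoint supports and $\psi_i(2^{-i})=1$. Pass to a rapidly converging subsequence of $u_i$, and take $c_i>0$ small enough. Then
$$v_{\tau,\alpha,\beta}=v+\sum_i\psi_i(\tau)\bigl(u_i-v+c_i(\alpha\cdot\zeta^i+\beta\cdot\xi^i)\bigr)$$
is a smooth deformation $V$ of $v$ with $d+8$ parameters.

Suppose that $V$ is weakly induced by $\chi$ from a deformation $W$ of $v$ with $m$ parameters, on discs $U$ and $U'$. Fix a large $i$, so that $U$ contains the core and all $n^2$ singular points of $u_i$. From now on $\tau=2^{-i}$. Write $u^{\alpha,\beta}=v_{\tau,\alpha,\beta}$ and $w^{\alpha,\beta}=w_{\chi(\tau,\alpha,\beta)}$. For small $(\alpha,\beta)$, the singular points of $w^{\alpha,\beta}$ in $\overline{U'}$ have total multiplicity at most $n^2$.

**Step 3: forcing condition 1.** Let $H_0$ be an equivalence from $u_i=u^{0,0}$ to $w^{0,0}$. The field $u_i$ has $n^2-2$ singular points, and two of them have index zero. Their images already have total multiplicity at least $n^2$. So $w^{0,0}$ has no other singular points, the points $H_0(N)$ and $H_0(N')$ are double, and the others are simple. The two double points are topologically saddle-nodes, so they are saddle-nodes. Their non-zero eigenvalues are negative and positive respectively.

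Take a small $\alpha_1$ for which $N'$ splits into a saddle and a source. By the intermediate value theorem, we can restore the two connections at $N'$ with small values of the corresponding parameters. We obtain arbitrarily small values of $\alpha$ such that, by Lemma 9, $u=u^{\alpha,\beta}$ is a regular field of $\widehat{\mathbf M}$ for all small $\beta$.

Let $H$ be an equivalence from $u$ to $w=w^{\alpha,\beta}$. The same count shows that $H(N)$ is a saddle-node with a negative eigenvalue, and that all other singular points of $w$ are simple. So $w$ satisfies condition 1. Since the divergence is positive near $H_0(N')$, the point $H(N)$ is close to $H_0(N)$.

The total multiplicity is still $n^2$. Hence $H_0(N')$ has split into a node and a saddle $J'$. The characteristic number of $J'$ tends to zero as $(\alpha,\beta)\to0$.

**Step 4: forcing condition 3.** Surround the four cycles $H_0(K_j^\pm)$ of $w^{0,0}$ by annular traps. They remain traps for $w$.

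The saddles $H(L),H(R),H(J)$ lie on polycycles and are joined to $H(N)$ by chains of connections. So they lie in the region bounded by the four traps. The saddles of $w$ in this region are $J'$ and the continuations of $H_0(L)$, $H_0(R)$, $H_0(E)$, $H_0(I)$. The last two lie on no polycycle, because both stable separatrices of the first and both unstable separatrices of the second meet traps.

Thus the set $\{H(L),H(R),H(J)\}$ consists of $J'$ and the continuations of $H_0(L)$ and $H_0(R)$. The product of their characteristic numbers tends to zero as $(\alpha,\beta)\to0$.

The remaining conditions of Definition 3 are topological. So we can fix one of the values $\alpha$ from Step 3 such that $w^{\alpha,\beta}\in\widehat{\mathbf M}$ for all small $\beta$.

**Step 5: counting parameters.** At each point $(\alpha,\beta)$, vary the two parameters that split $l$ and change $\eta$. This gives a family $u_{\varepsilon,\eta}$ as in Theorem 4, and $\chi$ gives the family $w_{\varepsilon,\eta}$. Hence
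$$F_{u^{\alpha,\beta}}=F_{w^{\alpha,\beta}}.$$

The passage from $u_i$ to $u^{\alpha,0}$ changes neither $G$ nor the collar. So Lemma 6 shows that the left-hand side is an injective function of $\beta$. Therefore $\beta\mapsto\chi(\tau,\alpha,\beta)$ is injective, and $m\ge d$ by invariance of domain. Since $d$ is arbitrary, $v$ has no weakly versal deformation. $\square$

## 7. Further questions

We do not claim that the codimension $6$ in Theorem 1 is minimal, and the proof of Theorem 3 gives no explicit value of $n$. Three questions remain open here.

1. What is the least codimension of a class of vector fields on $S^2$ without weakly versal deformations?
2. What is the least $n$ for which Theorem 3 holds?
3. Does every nilpotent singular point of finite codimension have a weakly versal deformation?
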